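\documentclass[reqno,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\wh}{\widehat}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sgn}{sgn}

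\title{Fluctuations of the free energy of Ising spin glasses\\ with sparse interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Sherrington--Kirkpatrick model with $N$ Ising spins and sparse, symmetrically distributed couplings. We prove that the signs of the couplings contribute $O(N^{2/3})$ to the variance of the log-partition function, at every temperature and every sparsity. It follows that the free energy is asymptotically Gaussian at every temperature, with a variance determined by the Parisi formula, when the mean degree diverges and is $o(N^{1/3})$. The same method applies to random regular graphs of any fixed degree. There, the log-partition function and the ground state energy of the $\pm1$ spin glass, the maximum cut, and the independence number all have fluctuations $O(N^{4/9})$, which improves the classical bound $O(N^{1/2})$ by a power of $N$.
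\end{abstract}

\section{Introduction}

A spin glass with pair interactions is described by the Hamiltonian
\begin{equation}\label{eq:H}
H_N(\sigma)=\sum_{i<j}M_{ij}\sigma_i\sigma_j,\qquad \sigma\in\{\pm1\}^N,
\end{equation}
with random couplings $M_{ij}$. In the model of Edwards and Anderson \cite{EA} each spin interacts with a few others, and in the model of Sherrington and Kirkpatrick (SK) \cite{SK} it interacts with all of them. Models on sparse random graphs \cite{VB,MP} lie between the two. In the basic example, $M_{ij}=\pm1/q$ with probability $q^2/(2N)$ each and $M_{ij}=0$ otherwise, so that the mean degree is about $q^2$.

Kim and Lee \cite{KL} asked how sparsity changes the fluctuation of the free energy $F_N=N^{-1}\log Z_N$, and answered the question when the hypercube is replaced by a sphere. For $q=N^\phi$ with $0<\phi<1/6$, they found that on both sides of the critical temperature the fluctuation is Gaussian of order $1/(q\sqrt N)$ and is carried by the single variable
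\begin{equation}\label{eq:Z}
\cZ:=\frac1N\Tr M^2-1 .
\end{equation}
Their proof uses that the spherical free energy is a function of the eigenvalues of $M$.

There is no such reduction for Ising spins. The variable $\cZ$ does not see the signs of the couplings, so one has to show that the signs contribute $o(N/q^2)$ to the variance of $\log Z_N$. General concentration inequalities give only $O(N)$. Matching moments with a Gaussian matrix produces an error $N/q^2$ in $\log Z_N$, which is the square of the fluctuation to be detected. What is needed is a gain of a power of $N$ in the variance, proved in the sparse model itself and inside the spin glass phase.

The same problem appears in its purest form on a random regular graph with couplings $\pm1$, where $\cZ$ is deterministic. Parisi and Rizzo \cite{PR} predicted that $\log Z_N$ then fluctuates on the same scale as in the SK model, far below $\sqrt N$. The goal of this paper is to prove such polynomial gains in both settings.

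\subsection{Main contribution}

We prove the following.
\begin{itemize}
\item (Theorem \ref{thm:sign}) For i.i.d.\ symmetric couplings of any sparsity, the signs contribute $O(N^{2/3})$ to the variance of $\log Z_N$ at every temperature. If the mean degree is at most $N^{1/3}$, the same holds for the ground state energy.
\item (Theorem \ref{thm:clt}) If $1\ll q\ll N^{1/6}$, then $F_N$ is asymptotically Gaussian at every temperature, including the critical one, and its fluctuation is an explicit multiple of $\cZ$. This is the Ising counterpart of the Gaussian regime of \cite{KL}, with the same upper limit on $q$.
\item (Theorem \ref{thm:reg}) On a random $d$-regular graph, for any fixed $d\ge3$, every concave graph parameter has variance $O(N^{8/9})$. This covers the $\pm1$ spin glass at positive and zero temperature, the maximum cut, the maximum bisection and the independence number.
\end{itemize}

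The main difficulty is that little quantitative information is available about the Gibbs measures of sparse models at low temperature. Our variance bounds use none. They rest on the symmetries of the disorder and on one positivity property: the response of the free energy to an additional edge is a semidefinite matrix. This property is the basis of the interpolation method for the \emph{mean} of the free energy \cite{FL,BGT,Sal}. We combine it with two matrix inequalities to show that the response is very sensitive to the disorder, and this controls the \emph{variance}.

We do not expect the exponents to be optimal. The variance in the Gaussian SK model at low temperature is of order $N^{1/3}$ \cite{OAI}, which suggests that Theorem \ref{thm:clt} holds for all $1\ll q\ll N^{1/3}$. We do not prove this. Unlike \cite{KL}, we also require the couplings to be identically distributed and symmetric.

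\subsection{Related works}

For the SK model, Gaussian fluctuations were proved at high temperature by Aizenman, Lebowitz and Ruelle \cite{ALR}, and at the critical temperature by Du and Huang \cite{DH}. Chatterjee \cite{Cha} proved $\Var\log Z_N=O(N/\log N)$ at every temperature, and Chen and Lam \cite{CL} extended superconcentration to non-Gaussian disorder. The principle that sensitivity to the disorder implies a small variance, which we use, is from \cite{Cha}. At low temperature, Aronow and Lopatto \cite{AL} recently obtained the bound $O(N^{7/15})$, also for the ground state energy, and the order $N^{1/3}$ was established in \cite{OAI}. For dense Gaussian couplings these exponents are better than ours. Their proofs rely on Gaussian interpolation and on the structure of the Parisi measure.

The fluctuations of the dense spherical model were determined by Baik and Lee \cite{BL}. The role of $\cZ$ in the spectrum of sparse matrices was found by Huang, Landon and Yau \cite{HLY}. For diluted Ising models, fluctuations at high temperature are studied in \cite{GT,Kos}, and disorder chaos in \cite{CP,CKS}.

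On random regular graphs, a martingale argument bounds the fluctuations of all the parameters above by $O(\sqrt N)$. Ding, Sly and Sun \cite{DSS} proved that the independence number has fluctuations $O(1)$ when $d$ is sufficiently large, and asked about small degrees. We know of no earlier bound $O(N^{1/2-c})$ for the independence number at small $d\geq 3$, or for the maximum cut or the spin glass ground state energy at any fixed $d\ge3$. Our class of parameters is a signed version of the one introduced by Salez \cite{Sal}.

\subsection{Organization of the paper}

Section \ref{sec:main} contains the definitions, the main results and the idea of the proof. Section \ref{sec:prelim} collects known facts and the two matrix inequalities. Theorems \ref{thm:sign}, \ref{thm:clt} and \ref{thm:reg} are proved in Sections \ref{sec:sign}, \ref{sec:clt} and \ref{sec:reg}, respectively. Two elementary verifications are left to the Appendix.

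\section{Definitions and Main Results}\label{sec:main}

\subsection{Definitions}

\begin{defn}[Interaction matrix]\label{def:M}
An \emph{interaction matrix} is a real symmetric $N\times N$ matrix $M$ with zero diagonal whose entries $M_{ij}$, $i<j$, are i.i.d., have a law symmetric about $0$, and satisfy $\E M_{12}^2\le1/N$. We write $T_{ij}:=|M_{ij}|$ and $T:=(T_{ij})$. We call $M$ \emph{sparse with parameter} $q=q(N)$ if, for some constants $C,\tau>0$,
\begin{equation}\label{eq:mom}
\E M_{12}^2=\frac1N,\qquad \lim_{N\to\infty}Nq^2\,\E M_{12}^4=\tau^2,\qquad \E M_{12}^8\le\frac{C}{Nq^6}.
\end{equation}
\end{defn}

\begin{defn}[Free energy]
For $0<\beta<\infty$, let
\[
Z_N:=\sum_{\sigma\in\{\pm1\}^N}e^{\beta H_N(\sigma)},\qquad F_N:=\frac1N\log Z_N,\qquad \Phi_\beta:=\frac1\beta\log Z_N,
\]
and let $\langle\cdot\rangle$ denote the Gibbs average. The ground state energy is $\Phi_\infty:=\max_\sigma H_N(\sigma)$.
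\end{defn}

We denote by $\cP(\beta)$ the limit of $\E F_N$ for Gaussian couplings of variance $1/N$, which is given by the Parisi formula.

A \emph{signed graph} is a multigraph on $[N]:=\{1,\dots,N\}$, with loops allowed, whose edges carry signs $\pm1$. \emph{Switching} at a vertex reverses the signs of the non-loop edges at that vertex. A \emph{signed vertex} is an element of $[N]\times\{\pm1\}$. For signed vertices $x=(v,\epsilon)$ and $y=(w,\epsilon')$, we write $xy$ for an edge between $v$ and $w$ with sign $-\epsilon\epsilon'$.

\begin{defn}[Concave parameter]\label{def:f}
A real function $f$ of signed graphs is a \emph{concave parameter} if it is invariant under switching and under relabelling of the vertices, and if for every $G$ the matrix $\Delta^G(x,y):=f(G+xy)-f(G)$ satisfies
\[
|\Delta^G(x,y)|\le1,\qquad\text{and}\qquad \sum_{x,y}\lambda_x\lambda_y\Delta^G(x,y)\le0\quad\text{whenever }\sum_x\lambda_x=0 .
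\]
\end{defn}

\subsection{Main Results}

Our first result holds at every sparsity, including bounded mean degree.

\begin{thm}[Superconcentration]\label{thm:sign}
There is an absolute constant $C$ such that, for every interaction matrix and every $\beta\in(0,\infty]$,
\begin{equation}
\E\big(\Phi_\beta-\E[\Phi_\beta\,|\,T]\big)^2\le C\big(N^{2/3}+N\sqrt\kappa\big),\qquad \kappa:=\E\min\{1,\beta^2M_{12}^2\},
\end{equation}
where $\kappa:=\p(M_{12}\ne0)$ if $\beta=\infty$. In particular, the bound is $O(N^{2/3})$ if $\beta\le N^{1/6}$ or if $N\p(M_{12}\neq0)\le N^{1/3}$.
\end{thm}

The second result identifies the fluctuation of the free energy.

\begin{thm}[Gaussian fluctuation at every temperature]\label{thm:clt}
Let $M$ be sparse with parameter $q$, where $q\to\infty$ and $q=o(N^{1/6})$. For every fixed $\beta\in(0,\infty)$,
\begin{equation}\label{eq:L2}
q\sqrt N\Big(F_N-\E F_N-\frac{\beta\cP'(\beta)}2\,\cZ\Big)\to0\quad\text{in }L^2 ,
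\end{equation}
and
\begin{equation}\label{eq:clt}
q\sqrt N\,(F_N-\E F_N)\Rightarrow\mathcal N\Big(0,\ \frac12\tau^2\beta^2\cP'(\beta)^2\Big).
\end{equation}
The limiting variance is positive.
\end{thm}

If $\cP$ is replaced by the limiting spherical free energy in the normalization of \cite{KL}, then $\beta\cP'(\beta)/2$ becomes $\beta^2$ at high temperature and $\beta-\frac14$ at low temperature. These are the two coefficients found there.

For $dN$ even, let $G_{N,d}$ be a uniformly random simple $d$-regular graph on $[N]$ with independent uniform signs on its edges.

\begin{thm}[Random regular graphs]\label{thm:reg}
For every $d\ge3$ there is a constant $C_d$ such that every concave parameter $f$ satisfies
\begin{equation}
\Var f(G_{N,d})\le C_dN^{8/9}.
\end{equation}
In particular, this holds for the maximum cut, the maximum bisection and the independence number. It also holds for $\Phi_\beta$, uniformly in $\beta\in(0,\infty]$, when $M$ is the signed adjacency matrix of $G_{N,d}$.
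\end{thm}

The concavity of these examples is checked in Appendix \ref{app:ex}.

\subsection{Main idea of proof}

Single out $n=N-s$ old vertices and average over the $s$ remaining new ones. Let $A(i,j)$ be the averaged response of the free energy to an edge between two old vertices. Let $K(j,\xi)$ be the response to an edge between the old vertex $j$ and a new vertex whose couplings to the old ones are $\xi$. We use two facts about these kernels.

First, a new vertex is statistically like an old one, and the response is positive semidefinite. This implies that $(KK^*)^{1/2}$ is close to $A$, with a polynomially small error $\varepsilon$ (Lemma \ref{lem:cavity}).

Second, $K$ is the gradient of a function of $\xi$ that has no linear part. Hence $KK^*=\sum_\alpha B_\alpha^2$ for some \emph{symmetric} matrices $B_\alpha$ that depend linearly on $K$. This implies that partial averaging over the disorder shrinks $K$ at least as much as it shrinks $(KK^*)^{1/2}$ (Lemma \ref{lem:avg}).

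Now forget the signs at a fraction $u$ of the old vertices. This destroys a fraction $u$ of the rows and a fraction $u$ of the columns of $A$, but only rows of $K$, since the new vertex is not forgotten. If $y$ is the norm of what remains of $K$, then what remains of $A$ has norm about $\sqrt{1-u}\,y$. The two facts give
\[
y\le\sqrt{1-u}\;y+C\varepsilon,\qquad\text{so that}\qquad y\le C\varepsilon/u .
\]
A martingale decomposition bounds the variance by $CN\int_0^1y^2\,\dd u\le CN\varepsilon$, plus the cost of averaging over the new vertices.

\section{Preliminaries}\label{sec:prelim}

All vector spaces are real and finite dimensional. We write $\|\cdot\|$ for the Hilbert--Schmidt norm, $\preceq$ for the semidefinite order, and
\[
\sS(K):=(KK^*)^{1/2},\qquad \|X\|_2:=(\E\|X\|^2)^{1/2}.
\]
A kernel on a product of two finite probability spaces is identified with its integral operator, so that $\|K\|^2$ is the mean square of the kernel. The set $[n]$ carries the uniform probability measure. The constant $C$ may change from line to line.

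We use the following known results.

\begin{prop}\label{prop:known}
\begin{itemize}
\item[(i)] (Efron--Stein) If $g$ is a function of independent variables and $g_e$ does not depend on the $e$-th variable, then $\Var g\le\sum_e\E(g-g_e)^2$.
\item[(ii)] (Schur) Entrywise positive integer powers of a positive semidefinite matrix are positive semidefinite.
\item[(iii)] (Araki--Yamagami \cite{AY}) $\|\sS(K)-\sS(K')\|\le\sqrt2\,\|K-K'\|$.
\item[(iv)] (\cite{Tal,Pan,ALR}) The limit $\cP$ exists, is convex and differentiable on $(0,\infty)$, and equals $\log2+\beta^2/4$ for $\beta<1$. In particular, $\cP'>0$.
\end{itemize}
\end{prop}

Our first matrix inequality is a form of the concavity theorems of Lieb \cite{Lieb} and Ando \cite{Ando} with exponent $1/2$. We give a direct proof.

\begin{lem}[Averaging]\label{lem:avg}
Let $(B_\alpha)$ be a finite family of bounded random symmetric matrices of the same size. Divide the coordinates into blocks, and let $S\succeq0$ be the square root of the block diagonal part of $\sum_\alpha B_\alpha^2$. Then, for every projection $\Pi$ onto a set of coordinates,
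\[
\sum_\alpha\|\Pi(\E B_\alpha)\Pi\|^2\le\|\Pi(\E S)\Pi\|^2 .
\]
\end{lem}

\begin{proof}
If there are $k$ blocks, replace each $B_\alpha$ by the $2^k$ matrices $2^{-k/2}JB_\alpha J$, where $J$ runs over the diagonal sign matrices that are constant on blocks. The left side is unchanged, and the sum of the squares becomes $S^2$. We may therefore assume that $S^2=\sum_\alpha B_\alpha^2$.

Let $(B'_\alpha),S'$ be an independent copy, and let $\delta>0$. On the space of matrices, define the self-adjoint operators
\[
\cB Y:=\sum_\alpha B_\alpha YB'_\alpha,\qquad \cL Y:=(S+\delta)Y,\qquad \cR Y:=Y(S'+\delta).
\]
By the Cauchy--Schwarz inequality,
\[
|\langle X,\cB Y\rangle|=\Big|\sum_\alpha\langle B_\alpha X,YB'_\alpha\rangle\Big|\le\|SX\|\,\|YS'\|\le\|\cL X\|\,\|\cR Y\| .
\]
Thus $\cL^{-1}\cB\cR^{-1}$ is a contraction. The operators $\cL$ and $\cR$ are positive and commute, so this contraction is similar to the self-adjoint operator $(\cL\cR)^{-1/2}\cB(\cL\cR)^{-1/2}$. The eigenvalues of the latter are therefore at most $1$, that is, $\cB\preceq\cL\cR$. Testing on $Y=\Pi$ and letting $\delta\to0$, we get
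\[
\sum_\alpha\Tr(\Pi B_\alpha\Pi B'_\alpha)\le\Tr(\Pi S\Pi S').
\]
Taking expectations proves the lemma.
\end{proof}

The second inequality compares a new vertex with the old ones.

\begin{lem}[Cavity estimate]\label{lem:cavity}
Let $\xi_1,\dots,\xi_s$, $s\ge2$, be i.i.d.\ with values in a finite set. Let $\cK$ be a random positive semidefinite matrix indexed by $[n]\cup\{c_1,\dots,c_s\}$, with entries bounded by $b$ in absolute value. Assume that the joint law is invariant under simultaneous permutations of the $c_i$ and the $\xi_i$. For $i,j\in[n]$, set
\begin{gather*}
A(i,j):=\E\,\cK(i,j),\qquad K(j,\xi):=\E[\cK(j,c_1)\,|\,\xi_1=\xi],\\
D(\xi,\xi'):=\E[\cK(c_1,c_2)\,|\,\xi_1=\xi,\ \xi_2=\xi'] .
\end{gather*}
Then
\begin{align}
\|\sS(K)-A\|^2&\le2\big(\|A\|^2-2\|K\|^2+\|D\|^2\big)+6b^2/s,\label{eq:cav1}\\
\|K1\|^2&\le b\,(1-1/s)\,\langle1,D1\rangle+b^2/s.\label{eq:cav2}
\end{align}
\end{lem}

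\begin{proof}
For arbitrary functions $v$ and $g$, evaluate the quadratic form of $\cK$ on the vector with entries $v(j)/n$ at $j\in[n]$ and $g(\xi_i)/s$ at $c_i$. Take the expectation and use $\cK(c_i,c_i)\le b$. This gives
\[
\begin{pmatrix}A&K\\K^*&(1-1/s)D+b/s\end{pmatrix}\succeq0 .
\]
Since $\Tr A\le b$, the Cauchy--Schwarz inequality for this form gives \eqref{eq:cav2}. The bound \eqref{eq:cav1} follows from Lemma \ref{lem:block} with $\delta=b/s$.
\end{proof}

\section{Superconcentration}\label{sec:sign}

In this section, we prove Theorem \ref{thm:sign}. All constants are absolute, and we write $\Phi=\Phi_\beta$.

The function $\Phi$ is $1$-Lipschitz in each coupling, so $\Var\Phi\le N$ and we may assume that $N$ is large. Since $|\Phi_\beta-\Phi_\infty|\le N/\beta$, we may assume $\beta<\infty$. We may also assume that $M_{12}$ takes finitely many values. Indeed, rounding $|M_{ij}|$ down to a finite grid does not increase $\E M_{12}^2$ or $\kappa$, and $\Phi$ converges in $L^2$ as the grid is enlarged and refined.

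Let $t$ run over the positive values of $T_{12}$, and put $w_t:=Nt^2\,\p(T_{12}=t)$, so that $\sum_tw_t\le1$. For a family $X=(X^t)$ of random variables or operators, let $\|X\|_w^2:=\sum_tw_t\|X^t\|_2^2$. Define the response matrix
\begin{equation}
\cK^t_{ij}:=\frac1{\beta t}\artanh\big(\tanh(\beta t)\langle\sigma_i\sigma_j\rangle\big).
\end{equation}
It has unit diagonal. It is positive semidefinite by Proposition \ref{prop:known}(ii), because the Taylor coefficients of $\artanh$ are nonnegative. For $i\ne j$, viewing $\Phi$ as a function of $M_{ij}$ alone, we have
\[
\cK^t_{ij}=\frac{\Phi(M_{ij}+t)-\Phi(M_{ij}-t)}{2t}.\qquad\text{We also set}\qquad \wh\cK^t_{ij}:=\frac{\Phi(t)-\Phi(-t)}{2t},
\]
which does not depend on $M_{ij}$. Since $|\Phi'|\le1$ and $0\le\Phi''\le\beta$, the two differ by at most $\min\{2,\beta T_{ij}\}$. Hence
\begin{equation}\label{eq:hat}
\|\cK_{ij}-\wh\cK_{ij}\|_w\le2\sqrt\kappa .
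\end{equation}

Let $\cF_n$ be the $\sigma$-field generated by the couplings inside $[n]$. Conditionally on $\cF_n$, Lemma \ref{lem:cavity} applies to $\cK^t$ with $s=N-n$, $c_i=n+i$ and $\xi_i=(M_{j,n+i})_{j\le n}$. Denote the resulting $\cF_n$-measurable kernels by $A^t,K^t,D^t$. Define $\wh K^t$ in the same way as $K^t$, with $\wh\cK^t$ in place of $\cK^t$. Put
\[
\varepsilon:=N^{-1/3}+\sqrt\kappa .
\]

\begin{lem}\label{lem:goodn}
There is an $n$ with $N^{2/3}\le N-n\le2N^{2/3}$ such that $\|\sS(\wh K)-A\|_w\le C\varepsilon$.
\end{lem}

\begin{proof}
The sequence $\rho_n:=\|\E[\cK_{12}|\cF_n]\|_w^2$ is nondecreasing and lies in $[0,1]$. Hence some $n$ in the stated range satisfies $\rho_{n+2}-\rho_{n+1}\le CN^{-2/3}$. By the exchangeability of the vertices and Jensen's inequality,
\[
\|A\|_w^2\le\rho_n+1/n,\qquad \|K\|_w^2=\rho_{n+1},\qquad \|D\|_w^2\le\rho_{n+2}.
\]
Since $\rho_n\le\rho_{n+1}$, \eqref{eq:cav1} gives $\|\sS(K)-A\|_w^2\le CN^{-2/3}$. Finally, $\|\sS(\wh K)-\sS(K)\|_w\le C\sqrt\kappa$ by Proposition \ref{prop:known}(iii) and \eqref{eq:hat}.
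\end{proof}

We fix this $n$. For $1\le m\le n$, let $\cG_m$ be generated by the magnitudes $T_{ij}$ inside $[n]$ and the couplings $M_{ij}$ inside $[m]$. For $m\ge2$, set
\[
y_m:=\sqrt{m/n}\ \big\|\E[\wh\cK_{12}\,|\,\cG_m]\big\|_w\le1 .
\]
The next lemma is the main step. It shows that little of the response survives once the signs at many more than $\varepsilon n$ vertices are forgotten.

\begin{lem}\label{lem:chaos}
For $2\le m<n$, we have $y_m\le C\varepsilon n/(n-m)$.
\end{lem}

\begin{proof}
We first construct the symmetric matrices. Among the functions of one coupling, the odd ones have the orthonormal basis
\[
o_t(z):=\sgn(z)\,\mathbf 1\{|z|=t\}\big/\sqrt{\p(T_{12}=t)} .
\]
Complete it to an orthonormal basis by even functions, one of which is the constant $1$. Let $(e_\alpha)$ be the product basis for functions of $\xi=(M_{j,n+1})_{j\le n}$, and let $|\alpha|$ be the number of odd factors of $e_\alpha$. For $x=(j,t)$, if the $j$-th factor of $e_\alpha$ is $1$, let $\alpha+x$ be the index obtained by replacing that factor by $o_t$. Otherwise $\alpha+x$ is undefined, and a coefficient with an undefined index is taken to be $0$.

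For $\psi=\sum_\alpha\psi_\alpha e_\alpha$, define
\[
\partial_x\psi:=\sum_\gamma\psi_{\gamma+x}\,e_\gamma,\qquad B_\alpha(\psi)_{xx'}:=\frac{\psi_{\alpha+x+x'}}{\sqrt{|\alpha|+1}} .
\]
The matrices $B_\alpha(\psi)$ are symmetric and linear in $\psi$. Suppose that $\psi(-\xi)=\psi(\xi)$. Then $\psi_{\gamma+x}=0$ whenever $|\gamma|=0$. Each $\gamma$ can be written as $\alpha+x''$ in exactly $|\gamma|$ ways, and $|\gamma|=|\alpha|+1$ in each of them. Therefore
\begin{equation}\label{eq:square}
\sum_\alpha\big(B_\alpha(\psi)^2\big)_{xx'}=\sum_{|\gamma|\ge1}\psi_{\gamma+x}\,\psi_{\gamma+x'}=\E_\xi\big[\partial_x\psi\;\partial_{x'}\psi\big].
\end{equation}

We apply this to $\psi:=\E[\Phi\,|\,\cF_{n+1}]$, whose coefficients are $\cF_n$-measurable. It is even in $\xi$, because reversing all couplings at the vertex $n+1$ preserves both $\Phi$ and the law of $M$. Since $\partial_{(j,t)}\psi$ is the integral of $\psi\,o_t$ over the $j$-th coordinate of $\xi$,
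\begin{equation}\label{eq:grad}
\partial_{(j,t)}\psi(\xi)=\sqrt{w_t/N}\ \wh K^t(j,\xi).
\end{equation}
Group the indices $x=(j,t)$ into blocks according to $t$. The diagonal blocks of \eqref{eq:square} are then $(nw_t/N)\,\sS(\wh K^t)^2$. Let $\Pi$ be the projection onto the indices with $j\le m$. Lemma \ref{lem:avg}, applied conditionally on $\cG_m$, gives
\begin{equation}\label{eq:upper}
\sum_\alpha\big\|\Pi\,\E[B_\alpha(\psi)|\cG_m]\,\Pi\big\|_2^2\le\frac nN\,\big\|\Pi\,\E[\sS(\wh K)|\cG_m]\,\Pi\big\|_w^2 .
\end{equation}

We next bound the left side from below. Let $\cG_m^+$ be generated by the magnitudes inside $[n+1]$ and the couplings inside $[m]\cup\{n+1\}$, and let $\psi^\circ:=\E[\Phi|\cG_m^+]$. Then $\psi^\circ_\alpha=0$ if $e_\alpha$ has an odd factor at some $j>m$, and $\psi^\circ_\alpha=\E[\psi_\alpha|\cG_m]$ otherwise. So $B_\alpha(\psi^\circ)$ equals either $0$ or $\Pi\,\E[B_\alpha(\psi)|\cG_m]\,\Pi$. Taking the trace of \eqref{eq:square} for $\psi^\circ$, we see that the left side of \eqref{eq:upper} is at least
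\[
\sum_x\E(\partial_x\psi^\circ)^2=\frac mN\big\|\E[\wh\cK_{1,n+1}|\cG_m^+]\big\|_w^2=\frac mN\big\|\E[\wh\cK_{12}|\cG_m^+]\big\|_w^2\ge\frac nN\,y_m^2 .
\]
Here we exchanged the vertices $2$ and $n+1$, which preserves $\cG_m^+$, and then used $\cG_m\subset\cG_m^+$.

Combining this with \eqref{eq:upper} and Lemma \ref{lem:goodn}, and then using \eqref{eq:hat}, we obtain
\[
y_m\le\big\|\Pi\,\E[A|\cG_m]\,\Pi\big\|_w+C\varepsilon\le\frac mn\big\|\E[\cK_{12}|\cG_m]\big\|_w+\frac1{\sqrt n}+C\varepsilon\le\sqrt{\frac mn}\;y_m+C\varepsilon .
\]
The lemma follows, since $1-\sqrt{m/n}\ge(n-m)/(2n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
Since $\cG_1\subset\sigma(T)$ and $\cG_n=\cF_n$,
\[
\E\big(\Phi-\E[\Phi|T]\big)^2\le\E\big(\Phi-\E[\Phi|\cF_n]\big)^2+\sum_{m=2}^n\E\big(\E[\Phi|\cG_m]-\E[\Phi|\cG_{m-1}]\big)^2 .
\]
At most $N(N-n)$ couplings are not inside $[n]$. By the Efron--Stein inequality, the first term is at most $N-n\le2N^{2/3}$.

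In passing from $\cG_{m-1}$ to $\cG_m$, we reveal the independent signs of $M_{jm}$ for $j<m$. If $T_{jm}=t$, reversing the sign of $M_{jm}$ changes $\E[\Phi|\cG_m]$ by $\pm2t\,\E[\wh\cK^t_{jm}|\cG_m]$. For fixed $t$, this last conditional expectation is independent of $M_{jm}$. The Efron--Stein inequality thus bounds the $m$-th summand by
\[
\sum_{j<m}\sum_tt^2\,\p(T_{12}=t)\,\big\|\E[\wh\cK^t_{jm}|\cG_m]\big\|_2^2\le y_m^2 .
\]
By Lemma \ref{lem:chaos},
\[
\sum_{m=2}^ny_m^2\le1+\sum_{k\ge1}\min\Big\{1,\frac{C\varepsilon^2N^2}{k^2}\Big\}\le C\varepsilon N=C\big(N^{2/3}+N\sqrt\kappa\big).\qedhere
\]
\end{proof}

\section{Gaussian Fluctuation}\label{sec:clt}

In this section, we prove Theorem \ref{thm:clt}. Constants may depend on $\beta$ and on the constants in \eqref{eq:mom}. By Theorem \ref{thm:sign}, it remains to analyze $\bar\Phi:=\E[\Phi|T]$.

For a pair $e=\{i,j\}$, let
\[
Q_e:=\E\big[\langle\sigma_i\sigma_j\rangle^2\,\big|\,T\big],\qquad a_e:=\frac\beta2\big(1-Q_e\big)\Big|_{T_e=0}.
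\]
Then $a_e$ is bounded and independent of $T_e$. The second derivative of $\Phi$ in $M_e$ is $\beta(1-\langle\sigma_i\sigma_j\rangle^2)$, and the derivatives of $\Phi$ of any fixed positive order are bounded. Expanding in $M_e$ and averaging over its sign, we find
\begin{equation}\label{eq:taylor}
\bar\Phi-\bar\Phi\big|_{T_e=0}=a_eT_e^2+O(T_e^4),\qquad \E\big[M_e\langle\sigma_i\sigma_j\rangle\,\big|\,T\big]=2a_eT_e^2+O(T_e^4).
\end{equation}

We use Lindeberg's replacement argument, as is standard for the SK model; see \cite{CH}. Suppose that an independent, symmetrically distributed vector of bounded dimension is replaced by another such vector with the same covariance. By Taylor's formula, the expectation of a function with bounded fourth derivatives changes by at most a constant times the sum of the two fourth moments.

\begin{lem}\label{lem:a}
We have $a_{12}\to\cP'(\beta)$ in $L^2$.
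\end{lem}

\begin{proof}
Replacing all couplings by Gaussian ones changes $\E F_N$ by $O(q^{-2})$. Moreover, $\Var F_N=O(1/N)$. Hence $\E[F_N|T]\to\cP$ in probability at every inverse temperature. These functions are convex in $\beta$ and $\cP$ is differentiable, so their derivatives also converge in probability. The derivative is $N^{-1}\E[\langle H_N\rangle|T]$, so \eqref{eq:taylor} and \eqref{eq:mom} give
\begin{equation}\label{eq:avg}
\frac2N\sum_ea_eT_e^2\to\cP'(\beta)\qquad\text{and}\qquad\frac2N\sum_eT_e^2\to1\qquad\text{in probability.}
\end{equation}

We now show that the $a_e$ are close to one another. Let $M'$ have the same magnitudes as $M$ and independent signs. For $\{k,l\}=\{1,2\}$ or $\{3,4\}$,
\[
\E[Q_{12}Q_{kl}]=\E\big[\langle\sigma_1\sigma_2\rangle_M^2\,\langle\sigma_k\sigma_l\rangle_{M'}^2\big].
\]
For each of the at most $4N$ pairs $e$ that meet $\{1,2,3,4\}$, replace the vector $(M_e,M'_e)$ by two independent copies of $M_{12}$. The covariance is unchanged, so the total error is $O(q^{-2})$. After the replacement, the joint law is invariant under permutations of the vertices $1,\dots,4$ in $M'$ alone, and the two choices of $\{k,l\}$ give the same value. Thus $\E(Q_{12}-Q_{34})^2=O(q^{-2})$.

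Setting one magnitude $T_e$ to zero changes $Q_{12}$, $Q_{34}$ and $a_{12}$ by $O(T_e)$. Hence $\E|a_{12}-a_{34}|=O(1/q)$. Comparing $a_{12}$ with its value at $T_{34}=0$, we also get
\[
N\,\E\big[T_{34}^2\,|a_{34}-a_{12}|\big]\le\E|a_{34}-a_{12}|+C\,\E T_{34}+CN\,\E T_{34}^3=O(1/q).
\]
Only $O(N)$ pairs meet $\{1,2\}$, so $\frac2N\sum_e(a_e-a_{12})T_e^2\to0$ in $L^1$. With \eqref{eq:avg} and the boundedness of $a_{12}$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
By the Efron--Stein inequality, \eqref{eq:taylor} and Lemma \ref{lem:a},
\[
\Var\Big(\bar\Phi-\cP'(\beta)\sum_eT_e^2\Big)\le CN^2\Big(\E T_{12}^4\;\E\big(a_{12}-\cP'(\beta)\big)^2+\E T_{12}^8\Big)=o(N/q^2).
\]
By Theorem \ref{thm:sign}, $\E(\Phi-\bar\Phi)^2=O(N^{2/3})$, which is also $o(N/q^2)$ because $q=o(N^{1/6})$. Since $F_N=\beta\Phi/N$, $\sum_eT_e^2=N(1+\cZ)/2$ and $\E\cZ=-1/N$, we obtain \eqref{eq:L2}.

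By \eqref{eq:mom}, the sum $\sum_eT_e^2$ has variance $(1+o(1))\tau^2N/(2q^2)$, and $\sum_e\E T_e^8=O(N/q^6)$. Lyapunov's theorem gives $q\sqrt N\cZ\Rightarrow\mathcal N(0,2\tau^2)$, and \eqref{eq:clt} follows. The variance is positive by Proposition \ref{prop:known}(iv).
\end{proof}

\section{Random Regular Graphs}\label{sec:reg}

In this section, we prove Theorem \ref{thm:reg}. Constants depend only on $d$, and we may assume that $N$ is large. To make room for new edges, we leave a small number of half-edges unmatched.

An \emph{$(n,\ell)$-configuration} $\omega$ has $\ell$ labelled \emph{stubs} and $(dn-\ell)/2$ labelled \emph{edges}. We refer to both as \emph{items}. A stub has one \emph{position} and an edge has two. Each vertex of $[n]$ has $d$ half-edges. These are placed in the $dn$ positions by a uniformly random bijection, and each position receives an independent uniform sign. Each position thus determines a signed vertex. Let $G(\omega)$ be the signed graph on $[N]$ that contains $xy$ for each edge of $\omega$ with signed vertices $x,y$. Let $z_i$ be the content (half-edge and sign) of the $i$-th stub, let $h_i$ be its signed vertex, and let $\mu:=\ell^{-1}\sum_i\delta_{h_i}$.

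Let $s=N-n$ and $c_i:=(n+i,+1)$. Take independent uniform $\xi_1,\dots,\xi_s\in[\ell]^{d-1}$, and form $G^*$ by adding to $G(\omega)$ an edge $c_ih_j$ for each $i$ and each entry $j$ of $\xi_i$. Write $\Delta=\Delta^{G^*}$, extended bilinearly to signed measures, and set
\begin{equation}
\bar f(\omega):=\E[f(G^*)\,|\,\omega],\qquad \cK(x,y):=-\Delta(\delta_x-\mu,\ \delta_y-\mu).
\end{equation}
By Definition \ref{def:f}, $\cK$ is positive semidefinite and $|\cK|\le4$. Conditionally on $\omega$, Lemma \ref{lem:cavity} applies to the matrix of $\cK$ at $h_1,\dots,h_\ell,c_1,\dots,c_s$, with $[\ell]$ in place of $[n]$. Denote the resulting kernels, which are functions of $\omega$, by $A,K,D$. The rows and the columns of $A$ sum to zero.

Put $R:=\lceil N^{2/9}\rceil$. For $0\le r\le R+1$, \emph{model $r$} is the above construction with
\[
s=2R-r,\qquad n=N-s,\qquad \ell=2R^2-(d-2)r .
\]
Then $dn-\ell$ is even, and each of $1/s$, $s/\ell$ and $\ell/N$ is $O(1/R)$. For $0<u<1$, reveal the content of each item independently with probability $1-u$. Let $\cG_u$ be generated by the set of revealed items and their contents. In model $r$, define
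\[
\rho_r:=\E A(1,2)^2,\qquad \chi_r(u):=\big\|\E[A(1,2)\,|\,\cG_u,z_1]\big\|_2^2 .
\]
Both are at most $16$. The first lemma replaces the exchangeability used in Section \ref{sec:sign}.

\begin{lem}\label{lem:stat}
In model $r$, for $0\le r\le R-1$, the following hold uniformly in $r$ and $u$.
\begin{itemize}
\item[(i)] Up to errors $O(1/R)$, the quantities $\|A\|_2^2$, $\|K\|_2^2$, $\|D\|_2^2$ and $\E\langle1,D1\rangle$ equal $\rho_r$, $\rho_{r+1}$, $\rho_{r+2}$ and $0$, respectively.
\item[(ii)] $\|\E[K|\cG_u]\|_2^2\ge\chi_{r+1}(u)-C/R$.
\item[(iii)] $\|\E[A|\cG_u]\|_2^2\le(1-u)\chi_r(u)+C/R$.
\end{itemize}
\end{lem}

\begin{proof}
The stubs are exchangeable, and tuples of labels with a repeated entry form a fraction $O(1/\ell)$ of all tuples. It therefore suffices to evaluate each kernel at one tuple of distinct labels. This already gives the claim on $\|A\|_2^2$.

Let $\omega'$ be a configuration of model $r+1$, with kernel $A'$. Let $v$ be the vertex of its first stub, and let $\cH$ be generated by $v$ and by the positions and signs of the $d$ half-edges of $v$. Outside an $\cH$-measurable event of probability $O(\ell/N)$, the vertex $v$ carries no loop and no other stub. In that case, delete $v$ and the first stub, and turn the $d-1$ edges at $v$ into stubs. Multiply the sign of each new stub by the signs of its former partner and of the deleted stub. After a relabelling determined by $\cH$, we obtain a configuration $\omega$ which, conditionally on $\cH$, has the law of model $r$.

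Let $\xi$ list the labels of the new stubs, and let $j$ be the label of the former second stub. Rename $v$ as $n+1$, and switch at it if the deleted stub had sign $-1$. Then the signed vertex of the first stub of $\omega'$ is $c_1$, and $G(\omega')$ is $G(\omega)$ together with the edges $c_1h_i$, $i\in\xi$. The measures $\mu$ of $\omega$ and $\omega'$ are at total variation distance $O(1/\ell)$. Hence the other $s-1$ new vertices can be given the same neighbors in both constructions with probability $1-O(s/\ell)$, and
\begin{equation}\label{eq:shift}
A'(1,2)=K(j,\xi)+O(1/R).
\end{equation}
This proves the claim on $\|K\|_2^2$. The items of $\omega$ correspond to the items of $\omega'$ other than the first stub, and given $\cH$ the content of each determines that of its counterpart. The content of the first stub of $\omega'$ is $\cH$-measurable, so Jensen's inequality and \eqref{eq:shift} give
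\[
\chi_{r+1}(u)\le\big\|\E[A'(1,2)\,|\,\cG_u,\cH]\big\|_2^2=\big\|\E[K|\cG_u]\big\|_2^2+O(1/R).
\]
This is (ii).

For $D$, start from model $r+2$, with kernel $A''$. With probability $1-O(\ell/N)$, the vertices of the first two stubs are distinct, are not adjacent, and carry no loop and no further stub. Deleting both of them as above gives $A''(1,2)=D(\xi,\xi')+O(1/R)$. Since the rows of $A''$ sum to zero, $\E A''(1,2)=O(1/\ell)$. This completes (i).

For (iii), let $I$ be the set of unrevealed stubs other than the second. The event $1\notin I$ contributes $(1-u)\chi_r(u)$ to $\|\E[A(1,2)|\cG_u]\|_2^2$. The value of $\E[A(i,2)|\cG_u]$ is the same for all $i\in I$. By symmetry and Jensen's inequality, the event $1\in I$ therefore contributes at most
\[
\frac1{\ell-1}\,\E\bigg[\frac{\mathbf 1\{I\ne\emptyset\}}{|I|}\Big(\sum_{i\in I}A(i,2)\Big)^2\bigg].
\]
Given $\omega$ and $|I|$, the sum is over a sample without replacement from $\ell-1$ bounded numbers whose total is $O(1)$. Its second moment is $O(|I|)$, so the contribution is $O(1/\ell)$.
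\end{proof}

The next lemma is the analogue of Lemma \ref{lem:chaos}.

\begin{lem}\label{lem:chaosreg}
There is an $r\in\{1,\dots,R\}$ such that $\int_0^1\chi_r(u)\,\dd u\le CR^{-1/2}$.
\end{lem}

\begin{proof}
Consider model $r$ with $0\le r\le R-1$, and put $\varepsilon_r^2:=\|\sS(K)-A\|_2^2+1/R$. By \eqref{eq:cav1}, Lemma \ref{lem:stat}(i) and telescoping,
\begin{equation}\label{eq:tele}
\sum_{r=0}^{R-1}\varepsilon_r^2\le2\sum_{r=0}^{R-1}(\rho_r-2\rho_{r+1}+\rho_{r+2})+C\le C .
\end{equation}

The function $\psi(j,\xi):=\E[f(G^*+c_1h_j)\,|\,\omega,\xi_1=\xi]$ on $[\ell]^d$ is symmetric in all of its $d$ arguments. Let $\Psi(j,\xi)$ be obtained from $\psi$ by centering first in $j$ and then in $\xi$. By the definition of $\cK$,
\[
K(j,\xi)+\Psi(j,\xi)=(K1)(j)+\E[V_j\,|\,\omega,\xi_1=\xi]-\E[V_j\,|\,\omega],\qquad V_j:=\Delta(\mu,\delta_{h_j}-\mu).
\]
The first term on the right has mean square $O(1/R)$, by \eqref{eq:cav2} and Lemma \ref{lem:stat}(i). Given $\omega$, the variable $V_j$ is a bounded symmetric function of $\xi_1,\dots,\xi_s$. Its centered projections on the individual $\xi_i$ are orthogonal and have equal norms, so each has mean square $O(1/s)$. With Proposition \ref{prop:known}(iii), we conclude that
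\begin{equation}\label{eq:Psi}
\|K+\Psi\|_2\le C\varepsilon_r,\qquad \|\sS(\Psi)-A\|_2\le C\varepsilon_r .
\end{equation}

Take an orthonormal basis $e_0=1,e_1,\dots,e_{\ell-1}$ of $L^2([\ell])$. The coefficients $\psi_{p_1,\dots,p_d}$ of $\psi$ in the product basis are symmetric in their indices. For a multi-index $\gamma$, let $|\gamma|$ be its number of nonzero entries. In these bases, the $(p,\gamma)$ entry of $\Psi$ is $\psi_{p,\gamma}$ if $p\ne0$ and $|\gamma|\ge1$, and is $0$ otherwise. For $\alpha\in\{0,\dots,\ell-1\}^{d-2}$, define the symmetric matrix
\[
(B_\alpha)_{pp'}:=\sqrt{\frac{d-1}{|\alpha|+1}}\ \psi_{p,p',\alpha}\,\mathbf 1\{p\ne0,\ p'\ne0\}.
\]
For $p,p'\ne0$, the symmetry in the $d-1$ entries of $\gamma$ gives
\[
\sum_\alpha(B_\alpha^2)_{pp'}=(d-1)\sum_{\gamma:\,\gamma_1\ne0}\frac{\psi_{p,\gamma}\,\psi_{p',\gamma}}{|\gamma|}=\sum_{|\gamma|\ge1}\psi_{p,\gamma}\,\psi_{p',\gamma}.
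\]
Thus $\sum_\alpha B_\alpha^2=\Psi\Psi^*$. The same identity holds for the symmetric function $\E[\psi|\cG_u]$. Lemma \ref{lem:avg}, applied conditionally on $\cG_u$ with one block and with $\Pi$ the identity, gives
\[
\|\E[\Psi|\cG_u]\|^2=\sum_\alpha\|\E[B_\alpha|\cG_u]\|^2\le\|\E[\sS(\Psi)|\cG_u]\|^2 .
\]
Together with \eqref{eq:Psi} and Lemma \ref{lem:stat}(ii) and (iii), this yields
\[
\sqrt{\chi_{r+1}(u)}\le\sqrt{(1-u)\chi_r(u)}+C\varepsilon_r .
\]
Let $y^2:=\sum_{r=1}^R\chi_r(u)$. By Minkowski's inequality, \eqref{eq:tele} and $\chi_0\le16$, we get $y\le\sqrt{1-u}\,y+C$, and hence $y\le C/u$. Therefore
\[
\frac1R\sum_{r=1}^R\int_0^1\chi_r(u)\,\dd u\le\int_0^1\min\Big\{16,\frac C{Ru^2}\Big\}\,\dd u\le CR^{-1/2}.\qedhere
\]
\end{proof}

We fix this $r$. Let $\omega$ be a configuration of model $r$, and let $k=(dn-\ell)/2$ be its number of edges. Joining its first two stubs into an edge gives an $(n,\ell-2)$-configuration $\omega^+$.

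\begin{lem}\label{lem:var}
We have $\Var\bar f(\omega^+)\le CNR^{-1/2}$.
\end{lem}

\begin{proof}
We reveal the $k+1$ edges of $\omega^+$ one at a time. Let $\cE_t$ be generated by the contents of the first $t$ edges of $\omega$, and write $\E_t[\,\cdot\,]$ and $\E_t[\,\cdot\,|\,\cdot\,]$ for expectations conditioned in addition on $\cE_t$. For $0\le t\le k$, the $(t+1)$-th martingale increment has the law of
\[
X:=\E_t[\bar f(\omega^+)\,|\,z_1,z_2]-\E_t\bar f(\omega^+).
\]
Let $\nu:=dn-2t\ge\ell$ be the number of unrevealed positions. Exchanging the half-edges in two positions, or reversing one sign, changes $\bar f$ by $O(1)$. For a stub, this holds because the expected number of added edges that use it is $O(s/\ell)$. In particular, $X$ is bounded.

\emph{Step 1: one endpoint carries little information.} Fix an unrevealed half-edge, and consider the conditional expectation of $\bar f(\omega^+)$ given $\cE_t$, the position of this half-edge and the sign there. By symmetry, it is the same for all unrevealed edge positions of $\omega^+$. For these positions it does not depend on the sign, since reversing both signs of an edge has no effect. For the $\ell-2$ stub positions it differs from this common value by $O(1)$. Hence
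\begin{equation}\label{eq:one}
\E_t[X|z_i]=O(\ell/\nu),\qquad i=1,2 .
\end{equation}

\emph{Step 2: decomposition of $X$.} The expected number of edges added in $G^*$ that use one of the first two stubs is $O(1/R)$. Thus $\bar f(\omega^+)=\E[f(G^*+h_1h_2)|\omega]+O(1/R)$, that is,
\begin{equation}\label{eq:join}
\bar f(\omega^+)=\bar f(\omega)+\eta_1+\eta_2-A(1,2)+O(1/R),\qquad \eta_i:=\E\big[\Delta(\delta_{h_i}-\tfrac12\mu,\ \mu)\,\big|\,\omega\big].
\end{equation}
We claim that if $V$ is a bounded function of $\omega$ that is invariant under permutations of the stubs $2,\dots,\ell$, then
\begin{equation}\label{eq:infl}
\big\|\E_t[V|z_1,z_2]-\E_t[V|z_1]\big\|_2^2\le C/\ell .
\end{equation}
To see this, condition on $\cE_t$ and $z_1$, and denote the difference by $g(z_2)$. The variables $g(z_2),\dots,g(z_\ell)$ are centered. They are nonpositively correlated, since the half-edges are sampled without replacement and the signs are independent. Therefore
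\[
(\ell-1)\,\E g(z_2)^2=\E\Big[V\sum_{i\ge2}g(z_i)\Big]\le C\big((\ell-1)\,\E g(z_2)^2\big)^{1/2},
\]
which proves \eqref{eq:infl}.

The claim applies to $\eta_1$, and to $\eta_2$ with the roles of the two stubs exchanged. To treat $\bar f(\omega)$, form $\tilde\omega$ by exchanging the half-edge in the first stub with that in a position chosen uniformly among the $\nu$ unrevealed ones, and resampling the sign of the first stub. The claim applies to $V:=\bar f(\omega)-\E[\bar f(\tilde\omega)|\omega]$. Given $\cE_t,z_1,z_2$, and given that the chosen position is not the second stub, $\tilde\omega$ has the law of $\omega$ given only $\cE_t,z_2$. Hence
\[
\E_t[\bar f(\omega)|z_1,z_2]=\E_t[V|z_1,z_2]+\E_t[\bar f(\omega)|z_2]+O(1/\nu).
\]
Inserting these facts into \eqref{eq:join}, we can write $X=Y_1+Y_2+W$, where
\[
Y_1:=\E_t[V+\eta_1|z_1],\qquad Y_2:=\E_t[\bar f(\omega)+\eta_2|z_2]-\E_t\bar f(\omega^+),
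\]
and $W$ is bounded and satisfies
\[
\E W^2\le2\theta_t+C/\ell,\qquad \theta_t:=\big\|\E_t[A(1,2)|z_1,z_2]\big\|_2^2 .
\]
Since $X$, $Y_1$ and $W$ are bounded, so is $Y_2$. By \eqref{eq:one}, $\E X^2\le C\ell/\nu+\|X\|_2\|W\|_2$, and therefore
\begin{equation}\label{eq:inc}
\E X^2\le2\theta_t+C/\ell+C\ell/\nu .
\end{equation}

\emph{Step 3: summation.} In the definition of $\chi_r(u)$, restrict to the event that the second stub is revealed, and forget the stubs $3,\dots,\ell$. By Jensen's inequality,
\[
\int_0^1\chi_r(u)\,\dd u\ge\sum_{t=0}^k\theta_t\binom kt\int_0^1(1-u)^{t+1}u^{k-t}\,\dd u=\sum_{t=0}^k\frac{(t+1)\,\theta_t}{(k+1)(k+2)}\ge\frac1{2(k+1)}\sum_{t=0}^k\theta_t .
\]
The last step uses that $\theta_t$ is nondecreasing in $t$. By Lemma \ref{lem:chaosreg}, $\sum_t\theta_t\le CNR^{-1/2}$. Since $|\bar f(\omega^+)-f(G(\omega^+))|\le ds$, the variance that remains after all edges are revealed is $O(R^2)$. Summing \eqref{eq:inc}, we get
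\[
\Var\bar f(\omega^+)\le C\big(NR^{-1/2}+N/\ell+\ell\log N+R^2\big)\le CNR^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $G$ be the signed graph of an $(N,0)$-configuration, that is, the usual configuration model with independent uniform edge signs. Delete all edges that meet the last $s$ vertices. Given its size, the remaining partial matching of the half-edges of $[n]$ is uniform, and it leaves at most $ds\le\ell-2$ of them unmatched. Delete further uniformly chosen edges until exactly $\ell-2$ are unmatched. The resulting graph has the law of $G(\omega^+)$, and $O(\ell)$ edges have been deleted. Under this coupling, $|f(G)-\bar f(\omega^+)|\le C\ell$. By Lemma \ref{lem:var},
\[
\Var f(G)\le C\big(NR^{-1/2}+R^4\big)\le CN^{8/9}.
\]
Conditioned on being simple, $G$ has the law of $G_{N,d}$, and the probability of this event is bounded below by a positive constant \cite{Bol}. Hence
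\[
\Var f(G_{N,d})\le\frac{\Var f(G)}{\p(G\text{ is simple})}\le CN^{8/9}.\qedhere
\]
\end{proof}

\appendix

\section{Technical details}

\subsection{Details in Proof of Lemma \ref{lem:cavity}}

\begin{lem}\label{lem:block}
Let $A$ and $D$ be symmetric, let $\delta>0$, and suppose that $\begin{pmatrix}A&K\\K^*&D+\delta\end{pmatrix}\succeq0$. Set $\Lambda:=\|A\|^2-2\|K\|^2+\|D\|^2$. Then
\[
\|\sS(K)-A\|^2\le2\Lambda+6\delta\Tr A .
\]
\end{lem}

\begin{proof}
Replacing $D$ by its positive part preserves the hypothesis and does not increase $\Lambda$, so we assume $D\succeq0$. Let $K_1:=KD^{1/2}(D+\delta)^{-1/2}$, $S:=\sS(K)$ and $S_1:=\sS(K_1)$. By the Schur complement criterion,
\[
0\preceq S^2-S_1^2=\delta K(D+\delta)^{-1}K^*\preceq\delta A .
\]
The square root is operator monotone, so $S\succeq S_1$, and
\begin{equation}\label{eq:S1}
\|S-S_1\|^2\le\Tr\big[(S-S_1)(S+S_1)\big]=\|K\|^2-\|S_1\|^2\le\delta\Tr A .
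\end{equation}
Conjugating the hypothesis by $\mathrm{diag}(I,D^{1/2}(D+\delta)^{-1/2})$ gives $\begin{pmatrix}A&K_1\\K_1^*&D\end{pmatrix}\succeq0$. By the polar decomposition, there is a contraction $U$ with $K_1U^*=S_1$. Testing on the vectors $(v,-U^*v)$ gives $2S_1\preceq A+D_1$, where $D_1:=UDU^*$. Hence $2\|S_1\|^2\le\langle S_1,A+D_1\rangle$. Using this, $\|D_1\|\le\|D\|$ and \eqref{eq:S1}, we get
\[
\|S_1-A\|^2+\|S_1-D_1\|^2\le\|A\|^2+\|D_1\|^2-2\|S_1\|^2\le\Lambda+2\delta\Tr A .
\]
The lemma follows from $\|S-A\|^2\le2\|S-S_1\|^2+2\|S_1-A\|^2$.
\end{proof}

\subsection{Examples of concave parameters}\label{app:ex}

The following computations are known; see \cite{FL,BGT,Sal}, and \cite{AL2} for bisections. In each case the invariance properties and the bound $|\Delta^G|\le1$ are clear, and we show that $\Delta^G$ is a constant minus a positive semidefinite matrix. Let $x=(v,\epsilon)$ and $y=(w,\epsilon')$.

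For the spin glass, let $f(G)=\beta^{-1}\log\sum_\sigma\exp(\beta\sum_eJ_e\sigma_i\sigma_j)$, where the inner sum runs over the edges $e=ij$ of $G$ and $J_e$ is the sign of $e$. Then
\[
\beta\Delta^G(x,y)=\log\cosh\beta-\sum_{k\ge1}\frac{\tanh^k\beta}k\,\big\langle(\epsilon\sigma_v)(\epsilon'\sigma_w)\big\rangle^k,
\]
and Proposition \ref{prop:known}(ii) applies. The conditions of Definition \ref{def:f} pass to the limit $\beta\to\infty$.

The remaining parameters ignore the signs. For the maximum cut, call two vertices equivalent if no maximum cut separates them. Then
\[
\Delta^G(x,y)=1-\sum_U\mathbf 1_U(v)\mathbf 1_U(w),
\]
where $U$ runs over the equivalence classes. The same formula holds for the maximum bisection, with maximum bisections in place of maximum cuts.

For the independence number, we do not allow a vertex with a loop in an independent set. Then $\Delta^G(x,y)=-\mathbf 1_U(v)\mathbf 1_U(w)$, where $U$ is the intersection of all maximum independent sets of $G$.

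\end{document}
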